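\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{times}

\theoremstyle{plain}
\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\renewcommand{\thesubsection}{\arabic{subsection}}

\newcommand\rk{\operatorname{rk}}
\newcommand\trdeg{\operatorname{tr.deg}}
\newcommand\NS{\operatorname{NS}}
\newcommand\CH{\operatorname{CH}}
\newcommand\Pic{\operatorname{Pic}}
\newcommand\pr{\operatorname{pr}}
\newcommand\Ql{\mathbb{Q}_{\ell}}

\begin{document}

\title{The dimension of the Severi varieties of a surface in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a smooth projective surface over an algebraically closed field of
any characteristic, and assume that its Picard number is less than its second
Betti number. We show that
\[
\dim V\leq g
\]
for every family $V$ of integral curves of geometric genus $g$ on $X$. It
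follows that the Severi varieties of a K3 surface of finite height have the
expected dimension in every genus.
\end{abstract}

\subsection{Introduction}

Let $X$ be a smooth projective surface over an algebraically closed field $k$.
By a \emph{family of curves of genus $g$} on $X$ we mean an irreducible locally
closed subset $V$ of the Hilbert scheme of $X$ whose closed points are integral
curves of geometric genus $g$. In characteristic zero, the dimension of such a
family is bounded by a first order calculation (Arbarello and Cornalba 1981;
Zariski 1982). If $f\colon C\rightarrow X$ is the normalization of a general
member $\Gamma$, then the tangent space to $V$ at $\Gamma$ embeds into the
space of sections of the normal sheaf of $f$ modulo torsion. This gives
\begin{equation}
\dim V\leq g \label{e1}
\end{equation}
when $X$ has a nonzero regular $2$-form, and
\begin{equation}
\dim V\leq-K_{X}\cdot\Gamma+g-1 \label{e2}
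\end{equation}
when $-K_{X}\cdot\Gamma\geq1$. The theory of Severi varieties starts from these
two inequalities.

Suppose instead that $k$ has characteristic $p\neq0$. The embedding depends on
generic smoothness and is no longer available, and (\ref{e1}) is false for
unirational K3 surfaces. It is therefore a problem to decide on which K3
surfaces the curves of genus $g$ move in the expected dimension $g$. For K3
surfaces that are not uniruled, this is known when $g\leq1$ (Chen, Gounelas,
and Liedtke 2022, \S2). We know of no result in the literature for $g\geq2$. As
for (\ref{e2}), it was proved for toric surfaces by tropical methods in Tyomkin
2013, and for rational curves on del Pezzo surfaces, with restrictions on $p$
in low degree, in Beheshti, Lehmann, Riedl, and Tanimoto 2023.

Write $\rho$ for the Picard number of $X$ and $b_{2}$ for its second Betti
number. We prove that (\ref{e1}) holds for all $g$ whenever
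\[
\rho<b_{2}.
\]
For $g=0$, this is essentially an observation of Shioda (1974). The hypothesis
can be checked in Witt vector cohomology. Indeed, $\NS(X)\otimes\mathbb{Z}_{p}$
embeds into $H^{2}(X,\mathbb{Z}_{p}(1))$, which is the kernel of $1-F$ on
$H^{1}(X,W\Omega_{X}^{1})$, and this gives
\begin{equation}
\rho\leq b_{2}-2h,\qquad h=\dim_{W[1/p]}H^{2}(X,W\mathcal{O}_{X})[1/p],
\label{e3}
\end{equation}
where $W=W(k)$ (Illusie 1979, II 5.12). Thus the theorem applies to all K3
surfaces of finite height and to all abelian surfaces that are not
supersingular, with no condition on $p$. It settles the problem for these K3
surfaces (Corollary \ref{c1}). It says nothing about supersingular K3 surfaces,
which we discuss at the end. When applied to a double cover, the argument also
proves (\ref{e2}) for del Pezzo surfaces with a smooth anticanonical curve
(Corollary \ref{c5}).

The proof goes through zero-cycles. Mumford (1968) attaches a $2$-form to a
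family of zero-cycles on a complex surface, and bounds the rational
equivalences in the family by the rank of that form. Bloch (1980, Appendix to
Lecture 1) replaces the form by a transcendental $\ell$-adic class, taken in
the Galois cohomology of a function field, and deduces in any characteristic
that $\CH_{0}(X)$ is not finite dimensional when $\rho<b_{2}$. We use Bloch's
class, but we keep it in the cohomology ring of a smooth projective model of
the field. There its order of nilpotence does the work of Mumford's rank.

\subsection{The rank of a zero-cycle}

Fix a prime $\ell\neq\mathrm{char}(k)$, and write $H^{i}(-)$ for
$H_{\mathrm{et}}^{i}(-,\Ql)$; we ignore Tate twists. Fix also an algebraically
closed field $\Omega$ of infinite transcendence degree over $k$. Varieties are
irreducible, subfields of $\Omega$ contain $k$, and transcendence degrees are
over $k$ unless we say otherwise.

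A \emph{model} is a smooth projective variety $Y$ over $k$ together with a
$k$-embedding $k(Y)\rightarrow\Omega$. Between two models there is at most one
morphism compatible with the embeddings. Such a morphism is surjective, and so
it induces an injection on cohomology. Every projective variety admits a
generically finite surjection from a smooth projective variety (de Jong 1996,
4.1). As $\Omega$ is algebraically closed, it follows that any two models are
dominated by a third. We set
\[
\mathcal{H}^{\ast}=\varinjlim\nolimits_{Y}H^{\ast}(Y).
\]
This is a graded ring containing each $H^{\ast}(Y)$ as a subring.

Let $M$ be a smooth projective variety over $k$, and let $x\in M(\Omega)$. The
\emph{locus} of $x$ is the closure of its image in $M$. By de Jong's theorem,
$x$ is induced by a morphism $u\colon Y\rightarrow M$ from a model, and
$u^{\ast}$ defines a ring homomorphism
$x^{\ast}\colon H^{\ast}(M)\rightarrow\mathcal{H}^{\ast}$ depending only on
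$x$.

\begin{lemma}
\label{l1}Let $Z$ be the locus of $x$, and let $\alpha\in H^{i}(M)$.
\begin{enumerate}
\item[(a)] If $i>2\dim Z$, then $x^{\ast}\alpha=0$.

\item[(b)] If $\alpha\cup[Z]\neq0$, then $x^{\ast}\alpha\neq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The image of $u$ is $Z$, which proves (a). Let $\eta$ be an ample class on $Y$,
and let $e=\dim Y-\dim Z$. Then $u_{\ast}(\eta^{e})=a[Z]$ with $a>0$, and so
$u_{\ast}(u^{\ast}\alpha\cup\eta^{e})=a\,\alpha\cup[Z]$. This proves (b).
\end{proof}

For the rest of this section, $X$ is a smooth projective surface with
$\rho<b_{2}$. The cup product is nondegenerate on $H^{2}(X)$ and on
$\NS(X)\otimes\Ql$, hence also on the orthogonal complement of the latter,
which is nonzero. We can therefore fix a class $\tau\in H^{2}(X)$ such that
\begin{equation}
\tau^{2}\neq0,\qquad\tau\cup[D]=0\text{ for all divisors }D. \label{e4}
\end{equation}
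For a zero-cycle $z=\sum a_{i}[x_{i}]$ on $X_{\Omega}$, with
$a_{i}\in\mathbb{Q}$, we define
\[
z^{\ast}\tau=\sum a_{i}\,x_{i}^{\ast}\tau\in\mathcal{H}^{2},\qquad
\rk(z)=\max\{j\geq0\mid(z^{\ast}\tau)^{j}\neq0\}.
\]
If there are $r$ points $x_{i}$, then
$z^{\ast}\tau=x^{\ast}(\sum a_{i}\pr_{i}^{\ast}\tau)$ for the point
$x=(x_{1},\ldots,x_{r})$ of $X^{r}$. Lemma \ref{l1}(a) therefore shows that
\begin{equation}
\rk(z)\leq\trdeg E\quad\text{if all the }x_{i}\text{ are rational over }
E\subset\Omega. \label{e5}
\end{equation}

\begin{lemma}
\label{l2}The class $z^{\ast}\tau$, and hence $\rk(z)$, depends only on the
class of $z$ in $\CH_{0}(X_{\Omega})\otimes\mathbb{Q}$.
\end{lemma}

\begin{proof}
We spread out, as in Bloch 1980 and Bloch and Srinivas 1983. Suppose that the
class of $z$ is zero. It is then already zero over a finitely generated
subfield of $\Omega$. Choose a model $Y$ whose function field contains this
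subfield and on which each $x_{i}$ is induced by a morphism
$u_{i}\colon Y\rightarrow X$. We have to show that
$\beta=\sum a_{i}u_{i}^{\ast}\tau$ is zero in $H^{2}(Y)$.

Let $G_{i}\subset Y\times X$ be the graph of $u_{i}$. The cycle
$\sum a_{i}[G_{i}]$ is zero in $\CH^{2}(X_{k(Y)})\otimes\mathbb{Q}$, and so it
is zero in $\CH^{2}(U\times X)\otimes\mathbb{Q}$ for some dense open
$U\subset Y$. On letting it act on $\tau$, we find that $\beta|_{U}=0$. By
purity, $\beta$ is a $\Ql$-linear combination of the classes of the components
of $Y\smallsetminus U$ of codimension one.

On the other hand, $\beta$ has degree zero on every curve $C\subset Y$, because
$\tau\cup u_{i\ast}[C]=0$ by (\ref{e4}). A numerically trivial divisor is zero
in $\NS(Y)\otimes\mathbb{Q}$ (Matsusaka 1957). This means that the degrees on
curves span the dual of $\NS(Y)\otimes\mathbb{Q}$, and so they also span the
dual of $\NS(Y)\otimes\Ql$. Hence $\beta=0$.
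\end{proof}

We shall need a lower bound for the rank. Only part (a) of the next lemma is
used in the proof of the theorem. In part (b), a class that is not ample serves
as a Lefschetz operator, as in Looijenga and Lunts 1997.

\begin{lemma}
\label{l3}Let $x=(x_{1},\ldots,x_{n})\in X^{n}(\Omega)$, let $c$ be the
codimension of its locus $Z$, and let $z=\sum[x_{i}]$.
\begin{enumerate}
\item[(a)] If $c=0$, then $\rk(z)=2n$.

\item[(b)] If $b_{1}(X)=0$, or if $X$ is an abelian surface, then
$\rk(z)\geq2n-2c$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\tau_{n}=\sum\pr_{i}^{\ast}\tau\in H^{2}(X^{n})$, so that
$z^{\ast}\tau=x^{\ast}\tau_{n}$. As $\tau^{3}=0$,
\[
\tau_{n}^{2n}=\frac{(2n)!}{2^{n}}\prod_{i=1}^{n}\pr_{i}^{\ast}(\tau^{2})\neq0,
\]
and (a) follows from Lemma \ref{l1}.

In (b) we may suppose that $c\leq n$. The map
$\tau^{2}\colon H^{0}(X)\rightarrow H^{4}(X)$ is bijective. So is
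$\tau\colon H^{1}(X)\rightarrow H^{3}(X)$: either both spaces are zero, or
$H^{\ast}(X)$ is the exterior algebra of a space of dimension $4$ and $\tau$ is
a nondegenerate bivector. Thus multiplication by $\tau$, together with the
grading, extends to an action of $\mathfrak{sl}_{2}$ on $H^{\ast}(X)$. In the
tensor product action on $H^{\ast}(X^{n})=H^{\ast}(X)^{\otimes n}$, the raising
operator is multiplication by $\tau_{n}$. Therefore $\tau_{n}^{2n-2c}$ is
injective on $H^{2c}(X^{n})$. The class $[Z]$ is nonzero because $Z$ has
positive degree, and so Lemma \ref{l1}(b) applies to $\tau_{n}^{2n-2c}$.
\end{proof}

\subsection{Theorem and corollaries}

For a curve $\Gamma\subset X_{\Omega}$, let $K(\Gamma)$ be the algebraic
closure in $\Omega$ of the residue field of its point in the Hilbert scheme of
$X$. This is the smallest algebraically closed subfield of $\Omega$ over which
$\Gamma$ is defined. Put $n(\Gamma)=\trdeg K(\Gamma)$.

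The components of a geometric generic fibre and their normalizations spread out
over a dense open subset of a finite cover of the base. Hence integrality and
the genera of the components are constructible in families of curves. In
particular, if $V$ is a family of curves of genus $g$, then an embedding
$k(V)\rightarrow\Omega$ defines an integral curve $\Gamma\subset X_{\Omega}$ of
geometric genus $g$ with $n(\Gamma)=\dim V$. We call it the \emph{generic
member} of $V$. Conversely, every integral curve in $X_{\Omega}$ is the generic
member of a family.

\begin{theorem}
Let $X$ be a smooth projective surface over an algebraically closed field. If
$\rho<b_{2}$, then every family of curves of genus $g$ on $X$ has dimension at
most $g$.
\end{theorem}

\begin{proof}
Let $\Gamma$ be the generic member of the family, let $K=K(\Gamma)$, and let
$n=n(\Gamma)$. Let $C$ be the normalization of $\Gamma$, regarded as a curve
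over $K$. Choose $x_{1},\ldots,x_{n}\in C(\Omega)$ such that
$K(x_{1},\ldots,x_{n})$ has transcendence degree $n$ over $K$. We use the same
letters for points of $C$ and for their images in $X$.

We first show that
\begin{equation}
\text{the locus of }(x_{1},\ldots,x_{n})\text{ is the whole of }X^{n}.
\label{e6}
\end{equation}
Let $E_{i}$ be the algebraic closure in $\Omega$ of the field generated over
$k$ by the coordinates of $x_{1},\ldots,x_{i}\in X(\Omega)$. If (\ref{e6})
fails, then $E_{i+1}$ has transcendence degree at most $1$ over $E_{i}$ for
some $i<n$, and so $x_{i+1}$ lies on a curve $D$ defined over $E_{i}$. But
$x_{i+1}$ is a generic point of $\Gamma$ over the composite $KE_{i}$. Hence
$\Gamma$ is an irreducible component of $D_{\Omega}$, and is defined over
$E_{i}$. This means that $K\subset E_{i}$, and so
\[
n+i=\trdeg E_{i}\leq2i,
\]
which contradicts $i<n$.

Let $z=\sum[x_{i}]$. By (\ref{e6}) and Lemma \ref{l3}(a), $\rk(z)=2n$. Now
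choose a point $o\in C(K)$. The divisor $z-(n-g)[o]$ on $C_{\Omega}$ has degree
$g$, and so, by the Riemann-Roch theorem, there is a linear equivalence
\[
z\sim[y_{1}]+\cdots+[y_{g}]+(n-g)[o],\qquad y_{j}\in C(\Omega).
\]
It pushes forward to a rational equivalence on $X_{\Omega}$. The points on the
right are rational over $K(y_{1},\ldots,y_{g})$, which has transcendence degree
at most $n+g$. Lemma \ref{l2} and (\ref{e5}) now give
\[
2n=\rk(z)\leq n+g.\qedhere
\]
\end{proof}

For a line bundle $L$ on $X$, the \emph{Severi variety} $V(L,g)$ is the set of
integral curves of geometric genus $g$ in $|L|$. On a K3 surface, a lower bound
for its dimension is obtained by letting the surface vary. This argument is
well known (cf. Bogomolov, Hassett, and Tschinkel 2011; Chen, Gounelas, and
Liedtke 2022, \S2). Combined with the theorem, it also shows that the curves
lift to characteristic zero without change of genus.

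\begin{corollary}
\label{c1}Let $X$ be a K3 surface of finite height over an algebraically closed
field of characteristic $p\neq0$.
\begin{enumerate}
\item[(a)] For all $L$ and $g$, every irreducible component of $V(L,g)$ has
dimension $g$.

\item[(b)] Let $f\colon C\rightarrow X$ be the normalization of a curve in
$V(L,g)$. The universal deformation ring of $(X,C,f)$ is a complete
intersection, flat over $W$, of relative dimension $19+g$. If $L$ is ample,
then $f$ lifts to a morphism from a smooth projective curve to a projective K3
surface over a discrete valuation ring finite and flat over $W$.
\end{enumerate}
\end{corollary}

\begin{proof}
The number $h$ in (\ref{e3}) is the height of $X$, and so the theorem applies.
Let $f$ be as in (b). The universal deformation ring of $X$ is
$B=W[[t_{1},\ldots,t_{20}]]$, and the locus to which the nontrivial line bundle
$L$ extends is defined by one equation $\phi$, which is not divisible by $p$
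(Deligne 1981, 1.2, 1.6).

The map $T_{C}\rightarrow f^{\ast}T_{X}$ is injective; let $N$ be its cokernel.
Relative to a given deformation of $X$, the pair $(C,f)$ has no infinitesimal
automorphisms, and its tangent and obstruction spaces are $H^{0}(C,N)$ and
$H^{1}(C,N)$. Hence the deformation ring $A$ of $(X,C,f)$ has a presentation
\[
A=B[[s_{1},\ldots,s_{a}]]/(r_{1},\ldots,r_{b}),\qquad a-b=\chi(N)=g-1.
\]
On any deformation, the determinant of $f_{\ast}\mathcal{O}_{C}$ extends $L$,
and so $A$ is an algebra over $B/(\phi)$. With $A_{0}=A\otimes_{B}k$, we obtain
\begin{equation}
20+g\leq\dim A\leq\dim B/(\phi)+\dim A_{0}=20+\dim A_{0}. \label{e7}
\end{equation}

Now $A_{0}$ is the completed local ring at $f$ of the moduli space
$\mathcal{M}$ of maps from smooth curves of genus $g$ to $X$ that are
birational onto a member of $|L|$. This is an algebraic space of finite type,
open in a stack of stable maps, and the morphism $\mathcal{M}\rightarrow|L|$ is
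injective with image $V(L,g)$. The theorem shows that $\dim A_{0}\leq g$.
Therefore equality holds throughout (\ref{e7}), for every $f$. This proves (a),
and it shows that $A$ is a complete intersection of dimension $20+g$.

Next,
\[
\dim A/(p)\leq\dim B/(p,\phi)+\dim A_{0}=19+g.
\]
As $A$ is Cohen-Macaulay, $p$ is not a zero divisor in it. Thus $A$ is flat
over $W$, and it has a point with values in a discrete valuation ring finite
and flat over $W$. When $L$ is ample, the corresponding formal lifting is
algebraic by Grothendieck's existence theorem.
\end{proof}

For an arbitrary curve $\Gamma$ on $X$, let $\delta(\Gamma)$ be the dimension
of the affine part of $\Pic^{0}(\Gamma)$. The next statement says that the
relative Jacobian of $|L|$ is $\delta$-regular in the sense of Ng\^{o} 2010,
\S7.1. Reducible and nonreduced curves are allowed.

\begin{corollary}
\label{c2}Let $L$ be an ample line bundle on a K3 surface of finite height. For
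every $d$, the curves $\Gamma\in|L|$ with $\delta(\Gamma)\geq d$ form a subset
of codimension at least $d$.
\end{corollary}

\begin{proof}
Let $m=L^{2}/2+1$. This is the dimension both of $|L|$ and of
$\Pic^{0}(\Gamma)$ for every $\Gamma\in|L|$. Let $\Gamma$ be the curve over
$\Omega$ given by a generic point of the subset, and let
$\Gamma_{1},\ldots,\Gamma_{r}$ be its reduced irreducible components, with
geometric genera $g_{1},\ldots,g_{r}$. Then $\delta(\Gamma)=m-\sum g_{i}$. As
$\Gamma$ is defined over the composite of the fields $K(\Gamma_{i})$, the
theorem gives $n(\Gamma)\leq\sum n(\Gamma_{i})\leq\sum g_{i}\leq m-d$.
\end{proof}

The lemmas also bound the rational equivalence classes themselves. Over
$\mathbb{C}$, statements of the following kind are proved with holomorphic
forms in Mumford 1968 and, for hyper-K\"{a}hler varieties, in Voisin 2016.

\begin{corollary}
\label{c3}Let $X$ be as in the theorem. Let $O$ be a closed subvariety of
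$X_{\Omega}^{n}$ whose points $(x_{1},\ldots,x_{n})$ all give the same class
$\sum[x_{i}]$ in $\CH_{0}(X_{\Omega})\otimes\mathbb{Q}$, and let $Z$ be the
smallest closed subvariety of $X^{n}$ with $O\subset Z_{\Omega}$.
\begin{enumerate}
\item[(a)] If $Z=X^{n}$, then $O$ is a point. In particular, no symmetric power
of $X$ is uniruled, even inseparably.

\item[(b)] If $b_{1}(X)=0$, or if $X$ is an abelian surface, then
$\dim O+\dim Z\leq2n$. In particular, $\dim O\leq n$.
\end{enumerate}
\end{corollary}

\begin{proof}
By Lemma \ref{l2}, the zero-cycles given by the points of $O$ all have the same
rank $r$. Embed $X^{n}$ in a projective space, and choose $\dim O$ hyperplanes
over $k$ that cut $Z$ in dimension $\dim Z-\dim O$. They have a common point on
$O$, and so $r\leq\dim Z-\dim O$ by (\ref{e5}). But $O$ also has a point with
locus $Z$, and so Lemma \ref{l3} gives $r\geq2\dim Z-2n$ in both cases. Hence
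$\dim O+\dim Z\leq2n$.

If the $n$th symmetric power of $X$ were uniruled, there would be a rational
curve through its geometric generic point. A component of the inverse image of
that curve in $X_{\Omega}^{n}$ would be a curve $O$ with $Z=X^{n}$.
\end{proof}

A surface with $\rho=b_{2}$ has no class $\tau$, but a double cover of it may
have one. The Jacobian in the proof of the theorem can then be replaced by a
Prym variety.

\begin{corollary}
\label{c4}Let $\pi\colon X\rightarrow Y$ be a finite separable morphism of
degree $2$ between smooth projective surfaces, with $\rho(X)<b_{2}(X)$ and
$\rho(Y)=b_{2}(Y)$, and let $L=\det(\pi_{\ast}\mathcal{O}_{X})^{-1}$. Then
every family $V$ of curves $\Gamma$ of genus $g$ on $Y$ satisfies
\[
\dim V\leq\max(g,\;L\cdot\Gamma+g-1).
\]
\end{corollary}

\begin{proof}
Let $\iota$ be the involution of $X$ over $Y$, and let $\tau$ be as in
(\ref{e4}). The class $\tau+\iota^{\ast}\tau$ comes from $Y$, and so it lies in
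$\NS(X)\otimes\Ql$. It is also orthogonal to all divisors. Hence
$\iota^{\ast}\tau=-\tau$.

Let $\Gamma$ be the generic member of $V$, let $K=K(\Gamma)$, and let $C$ be
the normalization of $\Gamma$ over $K$. We may suppose that $n=n(\Gamma)$ is
positive. Then $\Gamma$ is not contained in the branch locus, and
$C\times_{Y}X$ is a reduced curve. Each component $\Gamma^{\prime}$ of
$\pi^{-1}(\Gamma)$ has $K(\Gamma^{\prime})=K$. If there are two components,
then they have geometric genus $g$, and the theorem gives $n\leq g$.

Otherwise $C\times_{Y}X$ is integral, of arithmetic genus $2g-1+L\cdot\Gamma$.
Let $C^{\prime}$ be its normalization, which is also that of
$\Gamma^{\prime}$, and let $g^{\prime}$ and $J$ be the genus and the Jacobian
of $C^{\prime}$. As $C^{\prime}/\iota=C$, the abelian variety $P=(1-\iota)J$
has dimension
\[
g^{\prime}-g\leq L\cdot\Gamma+g-1.
\]
Choose $x_{1},\ldots,x_{n}\in C^{\prime}(\Omega)$ and $o\in C^{\prime}(K)$ as
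in the proof of the theorem, and let $z=\sum([x_{i}]-[\iota x_{i}])$. Then
$z^{\ast}\tau=2\sum x_{i}^{\ast}\tau$, and so $\rk(z)=2n$ by (\ref{e6}) and
Lemma \ref{l3}(a). The class of the divisor $z-n([o]-[\iota o])$ is a point of
$P(\Omega)$. It is therefore rational over an algebraically closed field $E$ of
transcendence degree at most $\dim P$ over $K$, and it is represented by a
divisor whose points are rational over $E$. Lemma \ref{l2} and (\ref{e5}) give
$2n\leq n+\dim P$.
\end{proof}

The last corollary applies to every del Pezzo surface with a smooth
anticanonical curve. By Bertini's theorem, this includes all those of degree at
least $3$. For $\mathbb{P}^{2}$, it gives another proof of the bound in Tyomkin
2013.

\begin{corollary}
\label{c5}Let $S$ be a smooth projective rational surface such that
$|{-K_{S}}|$ has positive dimension and contains a smooth irreducible curve.
Then every family $V$ of curves $\Gamma$ of genus $g$ on $S$ with
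$-K_{S}\cdot\Gamma\geq1$ satisfies
\[
\dim V\leq-K_{S}\cdot\Gamma+g-1.
\]
\end{corollary}

\begin{proof}
Choose a pencil in $|{-K_{S}}|$ containing the smooth curve. Its base scheme
lies on that curve, and after $K_{S}^{2}$ blow-ups we obtain a rational surface
$Y$ and a morphism $q\colon Y\rightarrow\mathbb{P}^{1}$ whose fibre $D$ over
$(0:1)$ is the strict transform of the curve. Thus $D$ is smooth of genus $1$.

Let $R=k[[t]]$, and let $\mathcal{Q}\subset\mathbb{P}_{R}^{2}$ be the conic
$uv=tw^{2}$. The map $(u+v:w)\colon\mathcal{Q}\rightarrow\mathbb{P}_{R}^{1}$ is
finite and flat of degree $2$. The special fibre of $\mathcal{Q}$ consists of
two lines, each mapping isomorphically onto $\mathbb{P}^{1}$, which meet in a
node lying over $(0:1)$. Let
$\mathcal{X}=Y\times_{\mathbb{P}^{1}}\mathcal{Q}$. Its special fibre $X_{0}$
consists of two copies of $Y$ glued along $D$. At the points of $D$, the scheme
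$\mathcal{X}$ is smooth over $\mathcal{Q}$, and at the other points of $X_{0}$
it is \'{e}tale over $Y_{R}$. Hence its fibre $X$ over an algebraic closure
$k^{\prime}$ of $k((t))$ is a smooth projective surface, which is connected
because $X_{0}$ is reduced and connected. It is a separable double cover of
$Y_{k^{\prime}}$, and the line bundle $L$ of Corollary \ref{c4} is
$q^{\ast}\mathcal{O}(1)$.

We claim that $\rho(X)<b_{2}(X)$. The vanishing cycles of a node have rank one
and lie in degree one (Deligne and Katz 1973, XV). Those of $\mathcal{X}$ are
their pull-back to $D$, and so there is an exact sequence
\[
H^{0}(D)\longrightarrow H^{2}(X_{0})\overset{\mathrm{sp}}{\longrightarrow}
H^{2}(X).
\]
As $H^{1}(Y)=0$, the Mayer-Vietoris sequence identifies the kernel of
$H^{2}(X_{0})\rightarrow H^{2}(Y)\oplus H^{2}(Y)$ with $H^{1}(D)$, which has
dimension $2$. This kernel therefore contains a class $\alpha$ with
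$\mathrm{sp}(\alpha)\neq0$. The degree of $\mathrm{sp}(\alpha)$ on a curve in
$X$ equals the degree of $\alpha$ on the specialization of the curve. This is
zero, because each component of the specialization lies in one of the copies of
$Y$. Thus $\mathrm{sp}(\alpha)$ is a nonzero class orthogonal to all divisors,
which proves the claim.

We may suppose that $\dim V>0$. After extending $k$ to $k^{\prime}$, apply
Corollary \ref{c4} to the family whose generic member is the strict transform
$\tilde{\Gamma}$ in $Y$ of the generic member $\Gamma$ of $V$. It has the same
dimension and genus as $V$, and
$L\cdot\tilde{\Gamma}=D\cdot\tilde{\Gamma}\leq-K_{S}\cdot\Gamma$. Since
$-K_{S}\cdot\Gamma\geq1$, both terms in the maximum are at most
$-K_{S}\cdot\Gamma+g-1$.
\end{proof}

\paragraph{The supersingular case.}

For abelian surfaces, the hypothesis of the theorem is necessary. To see this,
let $X$ be a supersingular abelian surface; we may suppose that $k$ is
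uncountable. The supersingular curves of genus $2$ have one modulus (see
Katsura and Oort 1987), and their Jacobians are all isogenous to $X$. Each of
them therefore maps onto a curve generating $X$, whose normalization is a
Frobenius twist of it. Hence $X$ contains uncountably many curves of geometric
genus $2$, no two of which are translates. Some translation-invariant family
contains infinitely many of them, and so has dimension at least $3$.

For K3 surfaces, one case is left undecided. Zou (2026, Theorem A) shows that
the supersingular K3 surfaces of Artin invariant at most $9$ are unirational,
and so (\ref{e1}) fails for them. If Artin's unirationality conjecture is true,
then it also fails for those of Artin invariant $10$. We prove nothing about
these surfaces.

\subsection{References}

\small\setlength{\parindent}{0in} \setlength{\parskip}{3pt}

Arbarello, Enrico; Cornalba, Maurizio: Footnotes to a paper of Beniamino Segre.
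Math. Ann. 256, 341--362 (1981).

Beheshti, Roya; Lehmann, Brian; Riedl, Eric; Tanimoto, Sho: Rational curves on
del Pezzo surfaces in positive characteristic. Trans. Amer. Math. Soc. Ser. B
10, 407--451 (2023).

Bloch, Spencer: Lectures on algebraic cycles. Duke University Mathematics
Series, IV. Duke University, Durham, NC, 1980.

Bloch, Spencer; Srinivas, Vasudevan: Remarks on correspondences and algebraic
cycles. Amer. J. Math. 105, 1235--1253 (1983).

Bogomolov, Fedor; Hassett, Brendan; Tschinkel, Yuri: Constructing rational
curves on K3 surfaces. Duke Math. J. 157, 535--550 (2011).

Chen, Xi; Gounelas, Frank; Liedtke, Christian: Curves on K3 surfaces. Duke
Math. J. 171, 3283--3362 (2022).

de Jong, A. Johan: Smoothness, semi-stability and alterations. Inst. Hautes
\'{E}tudes Sci. Publ. Math. 83, 51--93 (1996).

Deligne, Pierre: Rel\`{e}vement des surfaces K3 en caract\'{e}ristique nulle
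(r\'{e}dig\'{e} par L. Illusie). Surfaces alg\'{e}briques (Orsay, 1976--78),
58--79, Lecture Notes in Math., 868, Springer, Berlin, 1981.

Deligne, Pierre; Katz, Nicholas: Groupes de monodromie en g\'{e}om\'{e}trie
alg\'{e}brique (SGA 7 II). Lecture Notes in Math., 340, Springer, Berlin, 1973.

Illusie, Luc: Complexe de de Rham-Witt et cohomologie cristalline. Ann. Sci.
\'{E}cole Norm. Sup. (4) 12, 501--661 (1979).

Katsura, Toshiyuki; Oort, Frans: Families of supersingular abelian surfaces.
Compositio Math. 62, 107--167 (1987).

Looijenga, Eduard; Lunts, Valery: A Lie algebra attached to a projective
variety. Invent. Math. 129, 361--412 (1997).

Matsusaka, Teruhisa: The criteria for algebraic equivalence and the torsion
group. Amer. J. Math. 79, 53--66 (1957).

Mumford, David: Rational equivalence of $0$-cycles on surfaces. J. Math. Kyoto
Univ. 9, 195--204 (1968).

Ng\^{o}, Bao Ch\^{a}u: Le lemme fondamental pour les alg\`{e}bres de Lie. Publ.
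Math. Inst. Hautes \'{E}tudes Sci. 111, 1--169 (2010).

Shioda, Tetsuji: An example of unirational surfaces in characteristic $p$.
Math. Ann. 211, 233--236 (1974).

Tyomkin, Ilya: On Zariski's theorem in positive characteristic. J. Eur. Math.
Soc. 15, 1783--1803 (2013).

Voisin, Claire: Remarks and questions on coisotropic subvarieties and
$0$-cycles of hyper-K\"{a}hler varieties. K3 surfaces and their moduli,
365--399, Progr. Math., 315, Birkh\"{a}user, Cham, 2016.

Zariski, Oscar: Dimension-theoretic characterization of maximal irreducible
algebraic systems of plane nodal curves of a given order $n$ and with a given
number $d$ of nodes. Amer. J. Math. 104, 209--226 (1982).

Zou, Haitao: Rational multisections and unirationality of supersingular K3
surfaces. Preprint, arXiv:2611.26115 (2026).

\end{document}
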